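\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{problem}[definition]{Problem}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\newcommand{\heading}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Canonical forms for double cosets, strings and graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a canonical form of a graph with $n$ vertices, and a canonical representative of a double coset of two permutation groups of degree $n$, can be computed deterministically in time $n^{O(\log n)}$. For graphs of maximum degree $d$ the time is $n^{O(\log d)}$. The earlier bounds for canonical forms were Babai's $n^{(\log n)^{O(1)}}$ and, in terms of the degree, $n^{O(d/\log d)}$. Our bounds match those recently obtained for isomorphism testing by Hajiaghayi and JafariRaviz. They are special cases of one theorem: a set of $q$ strings of length $n$ can be canonized in time $(n+q)^{O(\log d)}$ under any group whose composition factors embed into $S_d$. For sets of strings this also improves Neuen's isomorphism test. The algorithm uses local certificates of constant size and needs neither coherent configurations nor the Split-or-Johnson routine.
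\end{abstract}

\maketitle

\section{Introduction}

\heading{Membership in products of permutation groups.}
Luks' $k$-membership problem \cite{Luks93} asks whether a permutation $a\in S_n$ lies in a product $G_1\cdots G_k$ of subgroups given by generators. For $k=1$ it is in {\bf NC} \cite{BLS87}. For $k\ge 3$ it is {\bf NP}-complete, and Lohrey, Rosowski and Zetzsche \cite{LRZ22} proved that this remains so for cyclic groups. They also solved the cyclic case of $2$-membership in polynomial time, and they point to general $2$-membership as the well-known open case. It is polynomially equivalent to string isomorphism and contains graph isomorphism \cite{Luks93}. Babai \cite{Babai16} solved it in quasipolynomial time, and Helfgott's analysis \cite{Helfgott} gives $n^{O(\log^2 n)}$. Very recently, Hajiaghayi and JafariRaviz \cite{HJ26} reached $n^{O(\log n)}$.

We have $a\in G_1G_2$ exactly if the double cosets $G_1aG_2$ and $G_1G_2$ coincide. In this paper we ask for more than a test of equality: we want a normal form for every double coset.

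\heading{Canonization problems.}
Let a group $G$ act on a set of objects. To \emph{canonize} an object $x$ under $G$ means to compute an object $x^*\in x^G$ that depends only on the orbit $x^G$, together with the coset $\{g\in G\mid x^g=x^*\}$. We call $x^*$ the \emph{canonical form} and the coset the \emph{placement} of $x$. Canonical forms decide isomorphism, and they allow objects to be sorted and looked up by isomorphism type. No polynomial-time reduction from graph canonization to graph isomorphism is known.

A \emph{string} is a map from a finite set $\Omega$ to an alphabet, and a group $G\le\Sym(\Omega)$ acts on strings by $x^g(\omega^g)=x(\omega)$. Let $\Gamma_d$ be the class of finite groups whose composition factors embed into $S_d$. This class is closed under subgroups and quotients \cite{Luks82}, and every permutation group of degree $n$ belongs to $\Gamma_n$. We always assume $d\ge2$.

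\begin{problem}[canonization of sets of strings]\label{problem}~\\
Input: a group $G\le S_n$ from $\Gamma_d$ and a set $X$ of $q$ strings of length $n$.\\
Output: a canonical form of $X$ under $G$ and its placement.
\end{problem}

For $q=1$ this is the string canonization problem of Babai and Luks \cite{BL83}. Over the alphabet $\{0,1\}$ it is the canonization problem for hypergraphs.

\heading{Main results.}
All algorithms in this paper are deterministic.

\begin{theorem}\label{thm-main}
Problem~\ref{problem} can be solved in time $(n+q)^{O(\log d)}$. In particular, strings of length $n$ can be canonized under arbitrary permutation groups in time $n^{O(\log n)}$.
\end{theorem}

\begin{corollary}\label{cor-double}
Given $G_1,G_2\le S_n$ and $a\in S_n$, one can compute in time $n^{O(\log n)}$ an element of $G_1aG_2$ that depends only on $G_1$, $G_2$ and this double coset. If $G_1,G_2\in\Gamma_d$, the time is $n^{O(\log d)}$.
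\end{corollary}

The decision versions of Corollary~\ref{cor-double} and of the case $q=1$ of Theorem~\ref{thm-main} follow from \cite{HJ26}, where canonization is left as a separate task. Our proof does not use that work. Whether $2$-membership can be solved in polynomial time remains open.

\heading{Application to graphs.}
Theorem~\ref{thm-main} yields the following bounds.

\begin{theorem}\label{thm-graphs}
Canonical forms of graphs with $n$ vertices can be computed
\begin{enumerate}[(a)]
\item in time $n^{O(\log n)}$ for all graphs,
\item in time $n^{O(\log d)}$ for graphs of maximum degree $d$,
\item in time $n^{O(\log d)}$ for $3$-connected graphs without a $K_{3,d}$-minor.
\end{enumerate}
\end{theorem}

Table~\ref{table} compares our results with the best earlier bounds that we know of.

\begin{table}[t]
\centering\small
\begin{tabular}{r|c|c|c|}
 & isomorphism & canonization & this paper (both)\\ \hline
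graphs & $n^{O(\log n)}$ \cite{HJ26} & $n^{(\log n)^{O(1)}}$ \cite{Babai19} & $n^{O(\log n)}$\\ \hline
degree $d$ & $n^{O(\log d)}$ \cite{HJ26} & $n^{O(d/\log d)}$ \cite{BKL83,BL83} & $n^{O(\log d)}$\\ \hline
hypergraphs, $\Gamma_d$ & $(n+q)^{(\log d)^{O(1)}}$ \cite{Neuen} & $n^{O(d)}q^{O(1)}$ \cite{SW19} & $(n+q)^{O(\log d)}$\\ \hline
\end{tabular}
\medskip
\caption{\label{table}Running times for isomorphism and canonization}
\end{table}

\heading{Outline of the proof.}
The hard case of Luks' recursion is a group that maps onto a large alternating group $\Alt(V)$. Babai treats it with local certificates for test sets $T\subseteq V$ of logarithmic size. This size ensures that the recursive calls have smaller domains. We use test sets of size $32$ and accept calls whose domain hardly shrinks. Such a call still destroys an alternating quotient of the group. In Section~\ref{sec-chains} we prove that this can happen only $O(\log n)$ times along any chain of subgroups.

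The certificates give either many automorphisms or a coloring of tuples from $V$ with little symmetry. In the second case an elementary argument produces a partition of $V$ or a bipartite graph on $V$. We canonize this graph by writing it as a string on at most two thirds of the current domain (Section~\ref{sec-alt}). If the domain has no room for the graph, the group is close to a wreath product. The problem then reduces to a computation in a solvable group (Section~\ref{sec-normal}).

\heading{Related work.}
The recursion over orbits and blocks is due to Luks \cite{Luks82}, and its use for canonical forms to Babai and Luks \cite{BL83}. Local certificates, affected orbits and the alternative between many automorphisms and a combinatorial structure are Babai's ideas \cite{Babai16,Babai19}. Our Lemma~\ref{lem-split} takes the place of his Design Lemma and Split-or-Johnson routine. Grohe, Neuen and Schweitzer \cite{GNS} gave the first $n^{(\log d)^{O(1)}}$ isomorphism test for $\Gamma_d$, and we use their bound on primitive groups. Sets of cosets were canonized by Schweitzer and Wiebking \cite{SW19,Wiebking}. Lemma~\ref{lem-supplement} adapts a bound of Guralnick, Mar\'oti and Pyber \cite{GMP} and uses the Frattini argument in the manner of Kantor and Luks \cite{KL90}. The proof depends on the classification of finite simple groups.

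\section{Preliminaries}\label{sec-prel}

\heading{Groups.}
Logarithms are to base $2$, $[n]=\{1,\dots,n\}$, and groups act on the right. For $G\le\Sym(\Omega)$ and $\Delta\subseteq\Omega$ we write $G_\Delta$ for the setwise and $G_{(\Delta)}$ for the pointwise stabilizer. If $\Delta$ is invariant or a block system, $G^\Delta$ is the induced group. A \emph{section} is a quotient of a subgroup. The groups $\Alt(\Omega)$ and $\Sym(\Omega)$ are the \emph{giants} on $\Omega$.

\begin{lemma}\label{lem-perfect}
Let $\psi$ be a homomorphism on $J$ and let $N_1,\dots,N_s\trianglelefteq J$. If every $\psi(N_i)$ contains a perfect group $S$, then so does $\psi(\bigcap_i N_i)$.
\end{lemma}

\begin{proof}
The iterated commutator $[N_1,\dots,N_s]$ lies in $\bigcap_iN_i$, and its image contains $[S,\dots,S]=S$.
\end{proof}

\heading{Primitive groups.}
A \emph{Cameron group} with parameters $(m,k,\ell)$, where $m\ge5$, $1\le k\le m/2$ and $\ell\ge1$, is a primitive group $P$ with $\Alt(m)^\ell\le P\le S_m\wr S_\ell$ acting on $\ell$-tuples of $k$-subsets of $[m]$. Its degree is $\binom mk^\ell$, and its socle $\Alt(m)^\ell$ is its only minimal normal subgroup. We use the following known facts.

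\begin{enumerate}[(F1)]
\item A primitive group of degree $r$ in $\Gamma_d$ that is not a Cameron group has order $r^{O(\log d)}$ \cite[Section~3]{GNS}. For $d\ge6$, a permutation group of degree $\ell$ in $\Gamma_d$ has order at most $d^{\ell-1}$ \cite[Lemma~2.2]{BCP82}. Hence the socle of a Cameron group in $\Gamma_d$ has index at most $(2d)^\ell$.
\item There is a constant $m_0$ with the following property. If $|V|=m\ge m_0$ and $X\le\Alt(V)$ has index less than $\binom m{\lfloor m/4\rfloor}$, then $\Alt(V\setminus T)\le X\le\Alt(V)_T$ for a unique set $T$ with $|T|<m/4$ \cite[Theorem~5.2A]{DM96}.
\item Every $6$-transitive group is a giant \cite[Section~7.3]{DM96}.
\item A primitive solvable group of degree $r$ has order at most $r^4$ \cite{Palfy,Wolf}. A solvable group of degree $n$ has derived length $O(\log n)$ \cite{Dixon}.
\end{enumerate}
We fix $t=32$ and a constant $m_0\ge1000$ as in (F2). By enlarging $d$ we may assume $d\ge m_0$.

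\heading{Algorithms.}
The following can be computed in polynomial time for permutation groups given by generators \cite{BLS87,Kantor85,Kantor90,KL90,Seress}:
\begin{itemize}
\item orbits, blocks, pointwise stabilizers, kernels and preimages;
\item the derived series, the solvable radical, the simple factors of the socle, and the natural action of a group isomorphic to an alternating group;
\item the intersection of two cosets if one of the two groups normalizes the other;
\item Sylow subgroups of normal subgroups, and their normalizers.
\end{itemize}
The cosets of a subgroup can be listed in time polynomial in the degree and the index.

Domains and alphabets are linearly ordered. The lexicographically least element of a coset, or of an orbit of tuples, is computable in polynomial time. Taking least coset representatives along the chain of point stabilizers gives a generating set that depends only on the group. We always use it. Thus groups and cosets have unique encodings, and whatever we compute from a group does not depend on how it was given.

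\heading{Two rules for canonization.}
These rules are from \cite{BL83}. A placement is a left coset of the stabilizer $\Aut_G(x^*)$. For a left coset $C=gH$, to canonize $x$ \emph{within} $C$ means to canonize $x^g$ under $H$ and to keep those $c\in C$ for which $x^c$ is the resulting form. This does not depend on the choice of $g$.

\smallskip\noindent
\emph{Union rule.} Let $\mathcal C(x)$ be a non-empty family of left cosets in $G$ with $\mathcal C(x^a)=a^{-1}\mathcal C(x)$ for all $a\in G$. Canonize $x$ within every $C\in\mathcal C(x)$ and let $x^*$ be the least resulting form. Then $x^*$ depends only on $x^G$. The union of the resulting cosets that give $x^*$ is closed under left multiplication by $\Aut_G(x)$, so it is the placement. The simplest example of such a family consists of all left cosets of a fixed subgroup.

\smallskip\noindent
\emph{Chain rule.} Let $W$ be invariant under $H$. To canonize the restriction $x|_W$ of a string, take the orbit $\Delta$ of the least untreated point of $W$ and canonize $x|_\Delta$ under $H^\Delta$. Move $x$ by a preimage of an element of the placement, replace $H$ by the stabilizer of the new $x|_\Delta$, and repeat. This uses canonizations under transitive groups whose degrees add up to $|W|$.

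\heading{Tame groups.}
To treat sets of strings we enlarge the class $\Gamma_d$.

\begin{definition}
A permutation group $G$ is \emph{tame} if it has a normal subgroup $F=A_1\times\dots\times A_s$ ($s\ge0$) such that $G/F\in\Gamma_d$, the $A_i$ have pairwise disjoint supports, and every $A_i$ is an alternating group of degree greater than $d$ that acts naturally on each of its non-trivial orbits.
\end{definition}

The $A_i$ are the simple factors of the socle that are not in $\Gamma_d$. So $F=F(G)$ is unique and computable, and it lies in the kernel of every homomorphism to a group from $\Gamma_d$.

\begin{lemma}\label{lem-tame}
Let $G$ be tame. Then the following groups are tame: normal subgroups of $G$, subgroups containing $F(G)$, stabilizers of strings, and the groups induced on invariant sets and on block systems. A primitive tame group is a giant or belongs to $\Gamma_d$.
\end{lemma}

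\begin{proof}
A normal subgroup meets $F$ in a product of some of the $A_i$. The claims about subgroups containing $F$ and about invariant sets are clear. An orbit of $F$ on blocks is the image of an orbit on points, so it is trivial or a natural orbit of a single $A_i$.

Let $H$ be the stabilizer of a string. Since the supports are disjoint, $H\cap F=\prod_i(H\cap A_i)$. Each $H\cap A_i$ consists of the even permutations that preserve every part of a partition of the natural domain of $A_i$. Let $F'$ be the product of the alternating groups on all parts of size greater than $d$. It is characteristic in $H\cap F$, and both $(H\cap F)/F'$ and $H/(H\cap F)$ are in $\Gamma_d$. So $H$ is tame.

If $G$ is primitive and $F\neq1$, then $F$ is transitive, and $G$ is a giant.
\end{proof}

\section{Chains of subgroups}\label{sec-chains}

This section bounds the depth of our recursion. Let $|V|=m$. A subset of $V$ is \emph{large} if it has more than $0.9m$ elements. A subgroup of $\Sym(V)$ is \emph{thin} if it has no section $\Alt(a)$ with $a>0.9m$.

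\begin{definition}
Let $H\le J\le\Sym(\Omega)$ and $\omega\in\Omega$. The pair $(J,H)$ is
\begin{itemize}
\item a \emph{cut} at $\omega$ if $|\omega^H|\le\frac23|\omega^J|$;
\item a \emph{break} at $\omega$ if there is an epimorphism $\psi:J\to\Alt(m)$ with $m\ge t$ such that $\psi$ is trivial on $J_{(\omega^J)}$, and $\psi(H)$ is thin and fixes at least five points.
\end{itemize}
Let $\rho(G,\omega)$ be the largest $s$ for which there is a chain
\begin{equation}\label{eq-chain}
G\ge J_1\ge H_1\ge J_2\ge H_2\ge\dots\ge J_s\ge H_s
\end{equation}
in which every $(J_i,H_i)$ is a cut or a break at $\omega$. Define $\beta(G,\omega)$ in the same way with breaks only.
\end{definition}

Neither number increases when we pass to a subgroup. Taking images and preimages of chains shows that both depend only on the group induced on $\omega^G$. For transitive $G$ we write $\rho(G)$ and $\beta(G)$.

\begin{theorem}\label{thm-chain}
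If $G$ is transitive of degree $n$, then $\rho(G)=O(\log n)$.
\end{theorem}

We first consider primitive groups. Let $v_p(X)$ be the exponent of the prime $p$ in the order of the group $X$.

\begin{lemma}\label{lem-small}
There is a constant $c_1$ such that $\beta(P)\le c_1\log r$ for every primitive group $P$ of degree $r$ that is not a Cameron group.
\end{lemma}

\begin{proof}
In a break, $|J:H|$ is divisible by $m(m-1)\cdots(m-4)$ and hence by $15$. So it suffices to find $p\in\{3,5\}$ with $v_p(P)=O(\log r)$.

Let $b\ne p$ be a prime and let $e$ be its order modulo $p$. The $p$-part of $b^{ej}-1$ is that of $j(b^e-1)$. Therefore
\begin{equation}\label{eq-gl}
v_p(\GL_a(b))\le a\log b+a\le2\log(b^a).
\end{equation}
This settles the case that $P$ is affine.

Otherwise the socle is $S^\ell$ with $S$ non-abelian simple, and $P$ embeds into $\Aut(S)\wr S_\ell$. Hence $v_p(P)\le\ell\,(v_p(\Aut S)+1)$. Put $r_0=r^{1/\ell}$. It remains to show that $v_p(\Aut S)=O(\log r_0)$. By the O'Nan--Scott theorem \cite[Chapter~4]{DM96}, either $r_0\ge|S|^{1/2}$, or $P\le P_0\wr S_\ell$ in product action, where $P_0$ is primitive of degree $r_0$ with socle $S$. The first case follows from $|\Aut S|\le|S|^2$. In the second case we may ignore finitely many groups $S$.

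If $S$ is of Lie type in characteristic $b$, the known minimal degrees and outer automorphism groups \cite[Chapter~5]{KlLi} show that $|\Out S|\le r_0^{O(1)}$ and that $S$ is a section of some $\GL_a(b)$ with $b^a\le r_0^{O(1)}$. We apply \eqref{eq-gl} with $p\neq b$. If $S=\Alt(m)$, then $P_0$ is not an action on subsets, since $P$ is not a Cameron group. So (F2) gives $r_0\ge\binom m{\lfloor m/4\rfloor}$, whereas $v_p(S_m)\le m$.
\end{proof}

\begin{lemma}\label{lem-blocks}
Let $G$ be transitive with block system $\mathcal B$, and let $B\in\mathcal B$. Then $\beta(G)\le\beta(G^{\mathcal B})+\beta(G_B^B)$.
\end{lemma}

\begin{proof}
Let $(J,H)$ be a break at $\omega\in B$ with epimorphism $\psi$, and put $\Delta=\omega^J$. We show that $(J^{\mathcal B},H^{\mathcal B})$ is a break at $B$ or $(J_B,H_B)$ is a break at $\omega$.

Let $U$ be the kernel of $J$ on the orbit of $B$ in $\mathcal B$. If $\psi(U)=1$, the first alternative holds. Otherwise $\psi(U)=\Alt(m)$. The groups $U_{(\Delta\cap B')}$, for $B'$ in the orbit of $B$, are normal in $U$ and conjugate in $J$. Their intersection lies in $J_{(\Delta)}\le\ker\psi$. By Lemma~\ref{lem-perfect} one of them, and hence each of them, lies in $\ker\psi$.

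Let $Z$ be the kernel of $J_B$ on $\Delta\cap B$, which is the $J_B$-orbit of $\omega$. Then $[Z,U]\le Z\cap U\le\ker\psi$. So $\psi(Z)$ is central in $\Alt(m)$ and therefore trivial. Since $U\le J_B$, the restriction of $\psi$ to $J_B$ is onto, and it gives the second alternative.
\end{proof}

Put $c_2=5c_1+7$ and define a monotone function $f$ by $f(y)=0$ for $y<32$ and $f(y)=c_2\log(y/16)$ for $y\ge32$.

\begin{lemma}\label{lem-points}
Assume that $\beta(P)\le f(r)$ for all transitive groups $P$ of degree $r\le N$. Let $X\subseteq[N]$, and consider a chain \eqref{eq-chain} in $S_N$ in which every pair is a break at some point of $X$. Then $s\le\sum_{j=1}^{|X|}f(N/j)$.
\end{lemma}

\begin{proof}
We use induction on $|X|$. For $x\in X$ let $\Delta_x$ be the largest orbit $x^{J_i}$ that contains no other point of $X$, or the empty set if there is none. Two orbits of groups from a chain are nested or disjoint. So the sets $\Delta_x$ are pairwise disjoint, and $|\Delta_x|\le N/|X|$ for some $x$. At most $f(N/|X|)$ pairs are breaks at $x$ with $x^{J_i}\subseteq\Delta_x$. Every other break at $x$ is also a break at another point of $X$, because the definition only involves the orbit $x^{J_i}$. Remove the former pairs and the point $x$.
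\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-chain}]
A chain contains at most $\log_{3/2}n$ cuts. We prove by induction on $n$ that $\beta(G)\le f(n)$, and that $\beta(G)\le f(n)-1$ if $n\ge32$ and $G$ is not a giant. For $n<32$ there are no breaks. Let $n\ge32$, so that $f(n)\ge c_2$.

\smallskip\noindent
\emph{Case 1: $G$ is imprimitive.} Lemma~\ref{lem-blocks} gives $\beta(G)\le f(a)+f(b)$ with $ab=n$ and $a,b\ge2$. This equals $f(n)-4c_2$ if $a,b\ge32$, and it is at most $f(n)-c_2$ otherwise.

\smallskip\noindent
\emph{Case 2: $G$ is primitive and not a Cameron group.} Apply Lemma~\ref{lem-small} and $\log n\le5\log(n/16)$.

\smallskip\noindent
\emph{Case 3: $G$ is a Cameron group with $k\ell\ge2$.} Then $G$ acts faithfully on $N=m\ell\le n/2$ points, and $\omega$ is a set $X$ of $k\ell$ of these points. Let $(J,H)$ be a break at $\omega$. An element of $J$ that fixes $x^J$ pointwise for all $x\in X$ also fixes $\omega^J$ pointwise. By Lemma~\ref{lem-perfect}, $(J,H)$ is thus a break at some $x\in X$. With $K=\min\{k\ell,\lfloor N/32\rfloor\}$, Lemma~\ref{lem-points} gives
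\[
\beta(G)\le\sum_{j=1}^Kf(N/j).
\]
For $K\le1$ this is at most $f(n)-c_2$. Let $K\ge2$. The function $y\log(N/y)$ is concave, increases on $(0,N/4]$, and takes the same value at $N/4$ and $N/2$. As $K\le N/4$ and $K\le k\ell\le N/2$, we get $(N/K)^K\le(m/k)^{k\ell}\le n$. From $K!\ge(K/\mathrm e)^K$ and $(\mathrm e/16)^2<1/32$ we conclude that
\[
\beta(G)\le c_2\log\frac{N^K}{16^K\,K!}\le c_2\log\bigl(n\,(\mathrm e/16)^K\bigr)\le f(n)-c_2 .
\]

\smallskip\noindent
\emph{Case 4: $G$ is a giant.} Take a chain of $s\ge2$ breaks and let $P_i$ be the group that $J_i$ induces on $\omega^{J_i}$. Call $P_i$ big if it is a giant of degree greater than $0.9n$. If $P_i$ is not big, then $\beta(P_i)\le f(n)-1$. This follows from Cases 1--3, the induction hypothesis and $c_2\log(10/9)\ge1$. So we are done unless $P_1$ is big. In that case the epimorphism of the first break induces an isomorphism $P_1\to\Alt(m)$, where $m\le n$. Then $P_2$ is a section of a thin subgroup of $\Alt(m)$, so it is not big. Hence $s\le1+\beta(P_2)\le f(n)$.
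\end{proof}

\section{Groups with a transitive normal subgroup}\label{sec-normal}

A \emph{colored coset} is a right coset $Jg\subseteq S_n$ together with a label. The group $S_n$ acts on colored cosets by right multiplication and keeps the labels. All labels will have polynomial length. The goal of this section is the following result, whose proof does not call the main recursion.

\begin{theorem}\label{thm-cosets}
Let $K\le S_n$ be tame and let $L\trianglelefteq K$ be transitive. Multisets of at most $d$ colored cosets, each fixed by $L$, can be canonized under $K$ in time $n^{O(\log d)}$.
\end{theorem}

\begin{lemma}\label{lem-supplement}
For $K$ and $L$ as above, one can compute in polynomial time a solvable group $R\le K$ with $|K:RL|\le n^{O(\log d)}$.
\end{lemma}

\begin{proof}
We first show that the solvable radical of $Q=K/L$ has index at most $n^{c\log d}$ for a constant $c$. If $K$ is primitive, this follows from (F1) and Lemma~\ref{lem-tame}, because in a Cameron group $L$ contains the socle.

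Otherwise let $\mathcal B$ be a non-trivial block system and $B\in\mathcal B$. Let $U$ be the kernel of $K$ on $\mathcal B$ and let $Z=K_{(B)}$. Since $K=LK_B$, the images $\bar U,\bar Z$ in $Q$ are normal, and
\[
Q/\bar U\cong K^{\mathcal B}/L^{\mathcal B},\qquad Q/\bar Z\cong K_B^B/L_B^B .
\]
The groups $K^{\mathcal B}$ and $K_B^B$ are tame, and $L^{\mathcal B}$ and $L_B^B$ are transitive. By induction it suffices to show that $\bar U\cap\bar Z$ is solvable. The groups $U_{(B')}$ for $B'\in\mathcal B$ are normal in $U$ and intersect trivially. They are the $L$-conjugates of $U\cap Z$, so they all have the same image $Y$ in $Q$. Their iterated commutator is trivial, hence $Y$ is nilpotent. As $[U,Z]\le U\cap Z$, the commutator subgroup of $\bar U\cap\bar Z$ lies in $Y$. This proves the bound.

Now start with $R_0=K$. While $R_0\cap L$ has a Sylow subgroup that is not normal in it, replace $R_0$ by the normalizer in $R_0$ of that subgroup. By the Frattini argument, $K=R_0L$ remains true. At the end $R_0\cap L$ is nilpotent. So the solvable radical $R$ of $R_0$ maps onto that of $Q$.
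\end{proof}

We need the algorithm of Babai and Luks for solvable groups in an abstract form. Let a solvable permutation group $R$ act on $[k]$ and on some objects. Assume that every object $X$ has \emph{restrictions} $X|_W$ for $W\subseteq[k]$, with unique encodings computable in polynomial time. We require that $X|_{[k]}$ determines $X$, that $X|_W$ determines $X|_{W'}$ for $W'\subseteq W$, that $R$ acts on restrictions by $(X|_W)^g=X^g|_{W^g}$, and that $R$ fixes $X|_\emptyset$. A \emph{task} consists of a group $H\le R$, disjoint $H$-invariant sets $W,\Delta$, and an object $X$ such that $H$ fixes $X|_W$. It asks to canonize $X|_{W\cup\Delta}$ under $H$.

\begin{lemma}[cf.~\cite{BL83}]\label{lem-scheme}
Canonization under $R$ reduces in polynomial time to at most $k^5$ tasks with $|\Delta|=1$.
\end{lemma}

\begin{proof}
Start with $H=R$, $W=\emptyset$ and $\Delta=[k]$. If $H$ is intransitive on $\Delta$, treat one orbit at a time as in the chain rule, and add it to $W$ afterwards. If $H$ is transitive and $|\Delta|>1$, apply the union rule to the kernel of a primitive action on $r\ge2$ blocks. By (F4), this gives tasks on sets of size at most $|\Delta|/r$ and of total size at most $r^4|\Delta|$. The bound follows by induction.
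\end{proof}

\begin{lemma}\label{lem-solvable}
Multisets of at most $m$ colored cosets can be canonized under a solvable group $R\le S_n$ in time $m^{O(\log n)}n^{O(1)}$.
\end{lemma}

\begin{proof}
First consider a single coset $X=Jg$. For $W\subseteq[n]$ let $X|_W$ be the $J$-orbit of the tuple $(w^{g^{-1}})_{w\in W}$. At most $n$ orbits of tuples indexed by $W\cup\{i\}$ extend a given $X|_W$. So in a task with $\Delta=\{i\}$, the $H$-orbit of $X|_{W\cup\{i\}}$ has at most $n$ elements. We list them, take the least one, and compute its stabilizer. By Lemma~\ref{lem-scheme}, a single coset can be canonized in polynomial time.

Now let $S$ be a multiset whose members are fixed by the term $R^{(\ell)}$ of the derived series. We use induction on $\ell$. For $\ell=0$ there is nothing to do. Let $\ell\ge1$ and $A=R^{(\ell-1)}$. Replace every $u\in S$ by the coset $\{g\in R\mid(u^*)^g=u\}$ with label $u^*$. This map is injective and commutes with $R$, so we may assume that all cosets lie in $R$. The $A$-orbit of $Jg$ is then represented by the coset $JAg$ with the same label.

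The set of $A$-orbits that meet $S$ can be canonized by induction, since $A$ fixes its members. Move $S$ accordingly and pass to the stabilizer of this set $\{O_1,\dots,O_k\}$, which we list in sorted order. The stabilizer acts on $[k]$. Let $S|_W$ be the part of $S$ in $\bigcup_{i\in W}O_i$. By Lemma~\ref{lem-scheme} it remains to solve at most $m^5$ problems of the following kind: canonize $S\cap O_i$ under a group $H\le R$ that fixes $O_i$.

Apply the union rule to the placements under $H$ of the single members $u\in S\cap O_i$. Such a placement is a coset of $H_{u^*}$ with $u^*\in O_i$. The group $A$ induces a transitive abelian group on $O_i$, so $A_{u^*}$ fixes $O_i$ pointwise. Since $(H_{u^*})^{(\ell-1)}\le A_{u^*}$, the induction hypothesis applies again.

Altogether there are at most $1+m^6$ calls with parameter $\ell-1$. By (F4) we can start with $\ell=O(\log n)$.
\end{proof}

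\begin{proof}[Proof of Theorem~\ref{thm-cosets}]
Take $R$ from Lemma~\ref{lem-supplement}. Since $L$ acts trivially, Lemma~\ref{lem-solvable} canonizes under $RL$ in time $d^{O(\log n)}=n^{O(\log d)}$. Apply the union rule to the cosets of $RL$ in $K$.
\end{proof}

\section{Groups with an alternating quotient}\label{sec-alt}

Throughout this section $G\le\Sym(\Omega)$ is tame and transitive, and $\varphi:G\to\Alt(V)$ is an epimorphism, where $V=[m]$ and $m_0\le m\le d$. We let $G$ act on $V$ through $\varphi$. Our aim is to canonize a string $x$ under $G$.

A subgroup $H\le G$ is \emph{easy} on an $H$-invariant set $W$ if $\rho(H,\omega)<\rho(G)$ for all $\omega\in W$. This holds if for every $\omega\in W$ there is a cut or break $(J,H')$ at $\omega$ with $H\le H'\le J\le G$. In particular, it holds if $|W|\le\frac23|\Omega|$. We allow recursive calls for $H^\Delta$ whenever $H$ is tame and easy on the orbit $\Delta$.

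The \emph{cost} of a procedure is the sum of the degrees of its recursive calls, divided by $|\Omega|$. Thus the chain rule for a group that is easy on $W$ has cost $|W|/|\Omega|$. Apart from the calls, every procedure below takes time $|\Omega|^{O(\log d)}$. The groups in the calls are tame by Lemma~\ref{lem-tame}; the one case that needs an additional argument is treated in Lemma~\ref{lem-host}.

\subsection{Local certificates of constant size}

Let $H\le G$ stabilize a set $T\subseteq V$ of size $t$ and induce a giant on it. We call an orbit $\Delta\subseteq\Omega$ of $H$ \emph{affected} if $H_{(\Delta)}$ acts trivially on $T$. Babai's definition uses the stabilizer of a single point instead. With our definition, part (b) of the next lemma holds for constant $t$. In return, part (a) does not promise smaller orbits.

\begin{lemma}\label{lem-affected}
\begin{enumerate}[(a)]
\item The kernel $H_{(T)}$ is easy on every affected orbit.
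\item The pointwise stabilizer in $H$ of all unaffected orbits induces a giant on $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be affected and let $J\le H$ be the preimage of $\Alt(T)$. If $J$ is intransitive on $\Delta$, then $(H,J)$ is a cut at every point of $\Delta$. Otherwise $(J,H_{(T)})$ is a break at every point of $\Delta$. This proves (a). For an unaffected orbit $\Delta$, the group $H_{(\Delta)}$ induces a non-trivial normal subgroup of a giant on $T$, which contains $\Alt(T)$. So (b) follows from Lemma~\ref{lem-perfect}.
\end{proof}

From now on, a \emph{tuple} is a sequence of $t$ distinct points of $V$.

\begin{lemma}\label{lem-cert}
At cost $m^{O(1)}$ one can compute
\begin{itemize}
\item a coloring $\chi_x$ of the tuples with $\chi_{x^a}(u^a)=\chi_x(u)$ for all $a\in G$, and
\item for every $t$-set $T$ whose orderings all have the same color, a subgroup of $\Aut_G(x)$ that stabilizes $T$ and induces a giant on it.
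\end{itemize}
\end{lemma}

\begin{proof}
Fix a $t$-set $T\subseteq V$ and put $T_0=[t]$. We maintain a left coset $C$ of a group $H\le G_{T_0}$ and an $H$-invariant set $U\subseteq\Omega$ such that $x^c|_U$ is the same for all $c\in C$. Initially $C=\{g\in G\mid T^g=T_0\}$ and $U=\emptyset$.

We stop if $H$ does not induce a giant on $T_0$, or if all affected orbits of $H$ lie in $U$. Otherwise let $W$ be the union of the affected orbits outside $U$. Canonize the restriction to $W$ within $C$. For this we use the union rule with the at most $t!$ cosets of $H_{(T_0)}$, and then the chain rule, as permitted by Lemma~\ref{lem-affected}(a). Replace $C$ by the result and $U$ by $U\cup W$, and repeat. The sets $W$ are pairwise disjoint, so the cost for $T$ is at most $t!$.

Let $C$, $H$ and $U$ have their final values. For an ordering $u$ of $T$ define
\[
\chi_x(u)=\{u^c\mid c\in C\}.
\]
Replacing $(x,T)$ by $(x^a,T^a)$ replaces $C$ by $a^{-1}C$ at every stage. This gives the first property.

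The color $\chi_x(u)$ is an $H$-orbit of orderings of $T_0$, and every such orbit is the color of some ordering of $T$. If these colors coincide, then $H$ induces $\Sym(T_0)$. So we stopped because all affected orbits lie in $U$. By Lemma~\ref{lem-affected}(b), $H_{(\Omega\setminus U)}$ induces a giant on $T_0$. For $c\in C$, this group preserves $x^c|_U$ and fixes all other positions, so it preserves $x^c$. Hence $cH_{(\Omega\setminus U)}c^{-1}$ is the required group.
\end{proof}

\subsection{Colorings with little symmetry}

Let $\chi$ be a coloring of the tuples and let $S\subseteq V$ with $|S|\le t$. For $w,w'\in V\setminus S$ write $w\sim_Sw'$ if $w=w'$ or the transposition $(w\,w')$ preserves the color of every tuple that contains all points of $S$. This is an equivalence relation.

By a \emph{structure} we mean a coloring of $V$, an equivalence relation on $V$, or a bipartite graph with sides $W$ and $D=V\setminus W$, where $W$ is large and $D\ne\emptyset$.

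\begin{lemma}\label{lem-split}
If $\sim_\emptyset$ has no large class, one can compute in time $m^{O(1)}$ a non-empty family $\mathcal F(\chi)$ of structures with thin automorphism groups such that $\mathcal F(\chi^\pi)=\mathcal F(\chi)^\pi$ for all $\pi\in\Sym(V)$.
\end{lemma}

\begin{proof}
A simple section of a group extension is a section of the kernel or of the quotient. In particular, a coloring of $V$ without a large class has a thin automorphism group. The family consists of the outputs of the following procedure for all possible choices.

Choose a maximal set $S$ such that $\sim_S$ has no large class. Then $|S|<t$. If $|S|=t-1$, choose an ordering of $S$. Color every $v\notin S$ by the list of the colors of the $t!$ orderings of $S\cup\{v\}$, and give $S$ an extra color. Outside $S$, the color classes are the classes of $\sim_S$. Output this coloring.

Let $|S|\le t-2$. For $v\notin S$ let $C_v$ be the large class of $\sim_{S\cup\{v\}}$. Draw an arc from $v$ to every $w\notin S\cup\{v\}\cup C_v$. All out-degrees are less than $m/10$. Color the points outside $S$ by their in-degrees and give $S$ an extra color. If no class is large, output this coloring. Otherwise let $W_0$ be the large class and $e$ the in-degree of its points. Counting arcs gives $e<m/9$.

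\medskip\noindent
\emph{Claim.} $e\ge1$.

\smallskip\noindent
Assume $e=0$. Take a tuple that contains $S$, an entry $w\in W_0$, and a point $w'\in W_0$ outside the tuple. The tuple has an entry $v\notin S\cup\{w\}$, and $w,w'\in C_v$. So replacing $w$ by $w'$ keeps the color. Since $|W_0|\ge3t$, the effect of any permutation of $W_0$ on the tuple is a sequence of such replacements. Hence $W_0$ lies in one class of $\sim_S$, a contradiction. This proves the claim.

\medskip
Let $Y$ be the undirected graph on $V$ formed by the arcs that end in $W_0$. Its degrees are less than $m/10+m/9<m/4$. By the claim it has fewer than $m/10$ isolated vertices. If no connected component is large, output the partition into components. Its automorphism group is a product of groups $S_a\wr S_b$ with $a\le0.9m$ and $b\le m/2$, so it is thin.

Otherwise choose a vertex in the large component and color $V$ by the distance from it. If no class is large, output this coloring. If there is a large class $W$, its distance is finite and positive. Output the bipartite graph of the edges of $Y$ between $W$ and $D=V\setminus W$. Every point of $W$ has a neighbor in $D$, so fewer than $m/4$ points of $W$ can have the same neighborhood. The automorphisms that fix $D$ pointwise therefore form a product of symmetric groups of degree less than $m/4$. As $|D|<m/10$, the automorphism group is thin.
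\end{proof}

\subsection{Bipartite graphs as strings}

We say that $G$ \emph{has room for} $V$ if, for every large $W\subsetneq V$ and $D=V\setminus W$, bipartite graphs with sides $W$ and $D$ can be canonized under $\Alt(W)\times\Alt(D)$ at cost at most $1$.

\begin{lemma}\label{lem-host}
In each of the following cases $G$ has room for $V$.
\begin{enumerate}[(a)]
\item There is a $G$-equivariant map $\sigma:\Omega\to\binom Vk$ with $2\le k<m/4$.
\item There are an epimorphism $\varphi':G\to\Alt(V')$ with $|V'|\ge m$ and $\ker\varphi'\ne\ker\varphi$, and $G$-equivariant maps $\sigma:\Omega\to V$ and $\sigma':\Omega\to V'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We give a tame group $H\le G$ that maps onto $\Alt(W)\times\Alt(D)$, an $H$-invariant set $\Omega'$ with $|\Omega'|\le\frac23|\Omega|$, and an injective $H$-equivariant encoding of the graphs as strings on $\Omega'$. The chain rule then proves the lemma.

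(a) Let $H=\varphi^{-1}(\Alt(W)\times\Alt(D))$ and $\Omega'=\{\omega\mid|\sigma(\omega)\cap D|=1\}$. The letter at $\omega$ is the number of edges inside $\sigma(\omega)$. The string records the number of neighbors of every $v\in D$ in every $(k-1)$-subset of $W$. Comparing subsets that differ in one point determines the indicator function of the neighborhood of $v$ up to a constant, and any one subset determines the constant. So the encoding is injective.

All fibers of $\sigma$ have the same size. Let $n_j$ be the number of $k$-sets with exactly $j$ points in $D$. If $|D|=1$, then $n_1/\binom mk=k/m<1/4$. Otherwise
\[
\frac{n_0n_2}{n_1^2}=\frac12\cdot\frac{|D|-1}{|D|}\cdot\frac{k-1}k\cdot\frac{|W|-k+1}{|W|-k+2}\ge\frac1{16}.
\]
Hence $n_0+n_2\ge n_1/2$ and $n_1\le\frac23\binom mk$.

(b) The map $(\varphi,\varphi')$ is onto $\Alt(V)\times\Alt(V')$. So $(\sigma,\sigma')$ is onto $V\times V'$ and has fibers of equal size. Identify $D$ with a subset of $V'$. Let $H$ be the preimage of $\Alt(W)\times\Alt(D)$ and $\Omega'$ the preimage of $W\times D$, and pull the adjacency matrix back to $\Omega'$. We have $|\Omega'|\le|\Omega|/10$. The normal subgroup $N=\ker\varphi\cap\ker\varphi'$ is tame, $F(N)$ is characteristic in $N$, and $H/N\in\Gamma_d$. Hence $H$ is tame.
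\end{proof}

\begin{theorem}\label{thm-room}
If $G$ has room for $V$, strings can be canonized under $G$ at cost $m^{O(1)}$.
\end{theorem}

\begin{proof}
Compute $\chi=\chi_x$ by Lemma~\ref{lem-cert}.

\smallskip\noindent
\emph{Case 1: $\sim_\emptyset$ has no large class.}
We canonize every structure in $\mathcal F(\chi)$ under $\Alt(V)$. Colorings and equivalence relations are canonized under $\Sym(V)$ by sorting. We keep the even part of the placement, after multiplying by $(1\,2)$ if it contains only odd permutations. For a bipartite graph, the even permutations that map $W$ to $[|W|]$ form at most two cosets of a product of two alternating groups. Here we use the assumption and the union rule.

The preimage under $\varphi$ of each placement is a coset of a group with thin image. Split it into at most $m^5$ cosets of the subgroup $H$ that fixes $1,\dots,5\in V$. Then $(G,H)$ is a break at every point, so $H$ is easy on $\Omega$. Apply the union rule to the family of all these cosets.

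\smallskip\noindent
\emph{Case 2: $\sim_\emptyset$ has a large class $W$.}
Lemma~\ref{lem-cert} provides a group of automorphisms of $x$ for every $t$-set $T\subseteq W$. Let $Q$ be generated by these groups. It preserves $\chi$ and hence $W$. Any two sequences of six distinct points of $W$ lie in a common $t$-set. So $Q$ is $6$-transitive on $W$, and it induces a giant by (F3).

For a bijection $b:W\to[|W|]$ let $C_b$ be the set of all $g\in G$ that induce $b$. The non-empty sets $C_b$ form a family as in the union rule. They are cosets of the group $H$ that fixes $[|W|]$ pointwise, and $(G,H)$ is a break at every point. The family is too big to list. However, $Q$ has at most two orbits on it under left multiplication, and cosets in the same orbit give the same canonical form. So we canonize within one coset from each orbit. The placement is $Q$ times the union of those resulting cosets that give the least form.
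\end{proof}

\subsection{The remaining case}

Now assume that there is an equivariant map $\Omega\to V$ whose fibers $B_1,\dots,B_m$ are the orbits of $N=\ker\varphi$. We say that $\varphi$ \emph{permutes rows} and call the $B_i$ the rows.

\begin{lemma}\label{lem-rows}
If $\varphi$ permutes rows, one can compute one of the following:
\begin{itemize}
\item a subgroup of index at most $m^t$ that contains $N$ and is easy on $\Omega$;
\item an identification $\Omega=V\times B$ such that $G=N\rtimes\Alt(V)$, where $\Alt(V)$ acts on the first coordinate only.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T=[t]$. The group $G_T$ has two orbits on $\Omega$: the union of the rows in $T$ and the union of the other rows. The first has size less than $\frac23|\Omega|$. If the second is affected, $G_{(T)}$ is easy on $\Omega$ by Lemma~\ref{lem-affected}(a).

Otherwise, by conjugation, every even permutation of any $t$ rows is induced by an element that fixes all other rows pointwise. Take such elements $g$ and $h$ for two $t$-sets with intersection $\{1\}$, both moving $B_1$. Let $\tau$ be the involution that exchanges $\omega$ and $\omega^h$ for all $\omega\in B_1$. It agrees with $h$ on the support of $g$, so $h^{-1}gh=\tau g\tau$. Hence $c=g^{-1}h^{-1}gh=(g^{-1}\tau g)\tau$ is a product of disjoint $3$-cycles on the sets $\{\omega,\omega^g,\omega^h\}$, $\omega\in B_1$.

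After conjugation, $c$ maps $B_1\to B_2\to B_3\to B_1$. For $j\ge3$ let $c_j$ be a conjugate of $c$ by an element that fixes $B_1\cup B_2$ pointwise and maps $B_3$ to $B_j$. All $c_j$ agree on $B_1$. Identify $B_2$ with $B=B_1$ through $c$, and $B_j$ with $B_2$ through $c_j$. Then $c_j$ acts as $(1\,2\,j)$ on the first coordinate. These cycles generate $\Alt(V)$.
\end{proof}

\begin{theorem}\label{thm-rows}
If $\varphi$ permutes rows, then either strings can be canonized under $G$ at cost $m^{O(1)}$, or one can compute an intransitive normal subgroup $M\trianglelefteq G$ with $\varphi(M)=\Alt(V)$.
\end{theorem}

\begin{proof}
In the first case of Lemma~\ref{lem-rows} we apply the union rule. So let $G=N\rtimes\Alt(V)$. Write the elements of $N$ as $g=(g_1,\dots,g_m)$ with $g_i\in\Sym(B)$, and put
\[
K=\{g_1\mid g\in N\},\qquad L=\{g_1\mid g\in N,\ g_2=1\}\trianglelefteq K .
\]
Any other pair of coordinates gives the same groups. Let $G^+$ be the subgroup of $K\wr\Sym(V)$ of those elements whose $m$ entries lie in a common coset of $L$. It has the normal subgroup $L\wr\Sym(V)$ with quotient $K/L$. Let $M$ be the commutator subgroup of $L\wr\Sym(V)$, so that $M\trianglelefteq G^+$.

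\medskip\noindent
\emph{Claim.} $M\le G\le G^+$.

\smallskip\noindent
Let $g\in N$, and let $\pi\in\Alt(V)$ map $j$ to $i$ and fix a third point $l$. Then $g^{-1}g^\pi$ has the entry $1$ at $l$ and the entry $g_i^{-1}g_j$ at $i$. So $g_i^{-1}g_j\in L$, which shows $G\le G^+$.

For $a\in L$ let $e_{ij}(a)$ have the entry $a$ at $i$, the entry $a^{-1}$ at $j$, and $1$ elsewhere. Take $g\in N$ with $g_1=a$ and $g_2=1$. Then
\[
g'=g\,(g^{(1\,2)(3\,4)})^{-1}=(a,a^{-1},*,*,1,\dots,1),\qquad g'\,(g'^{(1\,5)(6\,7)})^{-1}=e_{15}(a).
\]
So all $e_{ij}(a)$ belong to $N$. Since $[e_{12}(a),e_{13}(b)]=([a,b],1,\dots,1)$, they generate the group of all elements of $L^m$ whose product of entries lies in $[L,L]$. This group and $\Alt(V)$ generate $M$. The claim follows.

\medskip
We have $\varphi(M)=\Alt(V)$, and the orbits of $M$ are the sets $V\times\Delta$ for the orbits $\Delta$ of $L$. If $L$ is intransitive, we return $M$. Assume now that $L$ and $M$ are transitive.

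\smallskip\noindent
\emph{Step 1: canonization under $G^+$.}
Canonize the rows $x_1,\dots,x_m$ of $x$ under $K=N^{B_1}$. This has cost $1$. We represent the $L$-orbit of $x_i$ by the set $\{a\in K\mid(x_i^*)^a\in x_i^L\}$ with label $x_i^*$. This set is a right coset of $\Aut_K(x_i^*)L$ and is fixed by $L$. Let $S$ be the multiset of these $m$ colored cosets. It determines the orbit of $x$ under $L\wr\Sym(V)$, and an element of $G^+$ with entries in $La$ changes $S$ to $S^a$.

Canonize $S$ under $K$ by Theorem~\ref{thm-cosets}. For each member of $S^*$, apply the least element of the coset to its label. The resulting $m$ strings, in sorted order, are the rows of a string $x^+$. This is a canonical form of $x$ under $G^+$.

For $a\in K$ with $S^a=S^*$ we can find an element of $G^+$ with entries in $La$ that maps $x$ to $x^+$: match the rows, and intersect with $La$ the known cosets of $K$-isomorphisms between matched rows. In the same way we lift generators of the stabilizer of $S^*$ to automorphisms of $x^+$. The automorphisms of $x^+$ in $L\wr\Sym(V)$ are generated by the groups $\Aut_L(x_i^+)$ and the transpositions of equal rows. So we obtain the placement $cA$, where $A=\Aut_{G^+}(x^+)$.

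\smallskip\noindent
\emph{Step 2: canonization under $G$.}
The right coset $AMc^{-1}$ consists of all $a\in G^+$ with $(x^+)^a\in x^M$. It is fixed by $M$, and replacing $x$ by $x^g$ multiplies it by $g$ on the right. Canonize it under $G$ by Theorem~\ref{thm-cosets}, applied to $M\trianglelefteq G$. Let $e$ be the least element of the result and put $x^*=(x^+)^e$. This string depends only on $x^G$.

If $g$ lies in the placement just computed, then $x^*\in x^{gM}$. So $gM\cap cAe$ contains an element of $G$ that maps $x$ to $x^*$. The stabilizer $G_0$ of $AMe$ in $G$ satisfies $M\le G_0\le A^eM$, and $\Aut_G(x^*)=A^e\cap G_0$. This group is generated by $A^e\cap M$ and one element of $A^e\cap Mh$ for each generator $h$ of $G_0$. All these intersections take polynomial time because $M\trianglelefteq G^+$.
\end{proof}

\section{The canonization algorithm}\label{sec-algo}

\begin{theorem}\label{thm-tame}
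Strings of length $n$ can be canonized under tame groups in time $n^{O(\log d)}$.
\end{theorem}

Theorem~\ref{thm-main} follows at once. Write the $q$ strings in any order as the rows of one string on $[q]\times[n]$. The group $S_q\times G$ is tame on this set. Canonize under it, forget the order of the rows, and project the placement to $G$.

For the proof of Theorem~\ref{thm-tame} we need one more parameter, which pays for Cameron groups with $\ell\ge2$. A \emph{tower} for a transitive group $G\le\Sym(\Omega)$ is a chain $\mathcal T$ of invariant partitions from $\{\Omega\}$ down to the partition into singletons. If step $i$ divides every block into $r_i$ blocks, put
\[
\delta(\mathcal T)=\sum_i\max\{0,\log r_i-1\}\le\log|\Omega| .
\]
Refining a tower does not increase $\delta$. Neither does restricting it to an orbit of a subgroup, since this can only decrease the $r_i$.

\begin{lemma}\label{lem-tower}
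Given a tower $\mathcal T$ and $M\trianglelefteq G$, one can compute a tower $\mathcal T'$ with $\delta(\mathcal T')\le\delta(\mathcal T)$ that contains the partition into $M$-orbits.
\end{lemma}

\begin{proof}
Let $G=G_0\ge\dots\ge G_s=G_\omega$ be the stabilizers of the blocks of $\mathcal T$ that contain a point $\omega$. Let $\mathcal T'$ correspond to the chain
\[
G_0M\ge\dots\ge G_sM=G_s(G_0\cap M)\ge\dots\ge G_s(G_s\cap M)=G_s .
\]
With $a_i=|G_{i-1}\cap M:G_i\cap M|$, the indices are $r_i/a_i$ in the first half and $a_i$ in the second half. Splitting $r_i$ into two factors does not increase $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tame}]
By the chain rule we may assume that $G\le\Sym(\Omega)$ is transitive. Every call receives a tower $\mathcal T$, initially the trivial one, and hands restrictions of its current tower to its recursive calls. The canonical form depends on $G$ and $\mathcal T$. For the analysis put
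\[
\Phi=\rho(G)+\delta(\mathcal T)+\log|\Omega| .
\]
None of the three terms increases in a recursive call, and $\Phi=O(\log n)$ by Theorem~\ref{thm-chain}. We arrange that every call has the following property:
\begin{itemize}
\item[$(*)$] For some $\lambda\ge1$, the cost is $d^{O(\lambda)}$ and $\Phi$ drops by at least $\lambda$ in each recursive call.
\end{itemize}
The procedures of Section~\ref{sec-alt} satisfy $(*)$ with $\lambda=1$.

\medskip\noindent
\emph{The subroutine $\mathrm{Top}(M)$.}
Let $M\trianglelefteq G$ be intransitive. The subroutine either finishes the call, or returns an epimorphism onto an alternating group that permutes rows and has $M$ in its kernel. It may first replace $G$ by a subgroup of index $2$ that contains $M$.

Apply Lemma~\ref{lem-tower} and refine the tower so that $G$ induces a primitive group $P$ of degree $r\ge2$ on its first non-trivial partition. The group $M$ lies in the kernel of this action. By (F1) and Lemma~\ref{lem-tame} there is a constant $c$ such that $|P|\le r^{c\log d}$ or $P$ is a Cameron group with $m\ge m_0$. We take the first of the following cases that applies.

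\begin{enumerate}[(1)]
\item If $|P|\le r^{c\log d}$, apply the union rule and the chain rule to the kernel. Its orbits have size at most $|\Omega|/r$, so $(*)$ holds with $\lambda=\log r$.

\item If $\ell\ge2$, then $P\in\Gamma_d$. Apply the two rules to the preimage $H$ of the socle, which has index at most $(2d)^\ell$. The $\ell$ coordinates refine the first step of the tower into $\ell$ steps that are invariant under $H$. We hand on this refinement. It lowers $\delta$ by $\ell-1$, so $(*)$ holds with $\lambda=\ell-1$.

\item Let $\ell=1$. By the union rule we may replace $G$ by the preimage of the socle, which at most doubles the cost. If this group is intransitive, its orbits have size $|\Omega|/2$ and we finish with the chain rule. Otherwise we have an epimorphism $\varphi:G\to\Alt(V)$ with $|V|=m$. The number of orbits of $\ker\varphi$ is $r'=|\Alt(V):\varphi(G_\omega)|>1$. If $m>d$, a factor $A_i$ of $F(G)$ maps onto $\Alt(V)$; its orbits have size at most $m$, so $r'\le m$.
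\begin{itemize}
\item If $r'\ge\binom m{\lfloor m/4\rfloor}$, then $m\le d$ and $m!\le d^{O(\log r')}$. Apply the two rules to $\ker\varphi$. Then $(*)$ holds with $\lambda=\log r'$.
\item Otherwise (F2), applied to the groups $\varphi(G_\omega)$, gives an equivariant map $\Omega\to\binom Vk$ with $1\le k<m/4$. If $k\ge2$, then $r'>m$ and so $m\le d$. We finish by Lemma~\ref{lem-host}(a) and Theorem~\ref{thm-room}. If $k=1$, then $r'=m$. So $\varphi$ permutes rows, and we return it.
\end{itemize}
\end{enumerate}

\medskip\noindent
\emph{The call.}
If $G$ is a giant, we canonize by sorting as in the proof of Theorem~\ref{thm-room}. Otherwise $F(G)$ is intransitive, and we run $\mathrm{Top}(F(G))$. Suppose it returns $\varphi_1:G\to\Alt(V_1)$. Then $|V_1|\le d$, since $F(G)$ lies in the kernel. Apply Theorem~\ref{thm-rows}. If it yields a group $M$, run $\mathrm{Top}(M)$.

Suppose this returns $\varphi_2:G\to\Alt(V_2)$. The current group $G$ contains $M$, and we have $\varphi_1(M)=\Alt(V_1)$ and $\varphi_2(M)=1$. So both maps are onto and their kernels differ. The smaller of $V_1$ and $V_2$ has at most $d$ points. By Lemma~\ref{lem-host}(b), $G$ has room for it, and Theorem~\ref{thm-room} finishes the call.

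The choice among these cases depends only on $G$ and $\mathcal T$. So the result is a canonical form, by induction on the depth of the recursion.

\medskip\noindent
\emph{Running time.}
Let $d^{c'\lambda}$ bound the cost in $(*)$. We claim that the recursion tree of a call has at most $|\Omega|\,d^{(c'+1)\Phi}$ nodes. This is clear for a leaf. Otherwise, by induction, the number of nodes is at most
\[
1+d^{c'\lambda}\,|\Omega|\,d^{(c'+1)(\Phi-\lambda)}\le|\Omega|\,d^{(c'+1)\Phi}.
\]
So there are $n\,d^{O(\log n)}=n^{O(\log d)}$ calls, and each of them takes time $n^{O(\log d)}$.
\end{proof}

\section{Application to double cosets and graphs}

\begin{proof}[Proof of Corollary~\ref{cor-double}]
Encode $a$ by its permutation matrix, which is a string on $[n]\times[n]$. The pair $(g,h)\in G_1\times G_2$ maps it to the matrix of $g^{-1}ah$. So the orbits of such strings are the double cosets, and Theorem~\ref{thm-main} applies.
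\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-graphs}]
For (a), canonize the adjacency matrix under $S_n$.

For (b) and (c) we use a canonical version of a reduction of Neuen \cite{Neuen}. Start with the partition of a vertex-colored graph into color classes and alternate two operations. \emph{Refinement} separates vertices that have different numbers of neighbors in some class. \emph{Splitting} divides all classes of size at most $d$ into singletons. The graph is \emph{$d$-CR-bounded} if this ends with singletons only.

A connected graph of maximum degree $d$ is $d$-CR-bounded once one vertex has its own color, because after refinement the neighbors of a singleton lie in classes of size at most $d$. A $3$-connected graph without a $K_{3,d}$-minor is $d$-CR-bounded once three vertices have their own colors \cite{Neuen}. We can take the least form over all choices of these vertices, and we can sort connected components. So it suffices to canonize $d$-CR-bounded graphs.

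Along with the current partition $\mathcal P$ we maintain a set $C$ of bijections $\mathcal P\to[|\mathcal P|]$. It is a left coset of a group from $\Gamma_d$, and its construction commutes with graph isomorphisms. Initially $C$ contains only the numbering by colors.

In a refinement, every new class is described by a string on $\mathcal P$ that records the numbers of neighbors and marks the old class containing it. Canonize this set of strings within $C$ by Theorem~\ref{thm-main}. Each remaining bijection numbers the new classes by the ranks of their strings in the canonical set. These numberings form a coset of a section of the old group.

Before a splitting, canonize the string of class sizes within $C$. Then the size of the $i$-th class is the same for all bijections. Order the points of each split class in all possible ways, and number the new classes lexicographically. The new group is an extension of a product of symmetric groups of degree at most $d$ by a subgroup of the old group, so it lies in $\Gamma_d$.

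After $O(n)$ operations, $C$ is a set of numberings of the vertices. Canonizing the adjacency matrix within $C$ gives the canonical form of the graph.
\end{proof}

\end{document}
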